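\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\phi}{\varphi}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathcal F}}
\def\eps{\varepsilon}
\def\Per{{\rm Per}_s}
\def\dv{{\rm div}\,}

\title[Stationary nonlocal minimal surfaces]{Singularities of stationary\\
nonlocal minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $s\in(0,1)$, a planar cone which is stationary for the
$s$-perimeter is bounded by straight lines meeting at equal angles. We deduce that
any stationary nonlocal minimal surface in $\R^n$ has, outside a set of Hausdorff
dimension $n-3$, a unique tangent cone, made of hyperplanes meeting at equal angles.
Stability of the regular part excludes these crossings exactly when
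$s<s_*\approx 0.917$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and $s\in(0,1)$. The $s$-perimeter of a measurable set $E\subset\R^n$ in
an open set $\Omega$, introduced in~\cite{CRS}, is
$$ \Per(E,\Omega):=\iint_{(E\times E^c)\setminus(\Omega^c\times\Omega^c)}
\frac{dx\,dx'}{|x-x'|^{n+s}}.$$
The set $E$ is {\it stationary} in $\Omega$ if, for every smooth open set
$O\Subset\Omega$, its $s$-perimeter in $O$ is finite and
$$\frac{d}{dt}\Big|_{t=0}\Per(\Phi_t(E),O)=0$$
along the flow $\Phi_t$ of any vector field $\xi\in C^1_c(O,\R^n)$. We write
$\partial E$ for the set of points all of whose neighborhoods meet both $E$ and $E^c$
in positive measure. The {\it singular set} $\Sigma_E$ consists of the points of
$\partial E\cap\Omega$ near which $\partial E$ is not a smooth hypersurface. A
{\it cone} is a dilation invariant set with nonempty boundary.

For minimizers, Savin and Valdinoci~\cite{SV} showed that planar cones are flat, so
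that $\Sigma_E$ has dimension at most $n-3$. Minimizing cones are also flat for
$n\le7$ and $s$ close to $1$~\cite{CV}, and for $n=3$ and $s$ close to
$0$~\cite{Ts}. Singular ones exist for $n=8$~\cite{DW}, and for $n=7$ and small
$s$~\cite{Pa}.

Stationary sets form a much larger class. By a theorem of Millot, Sire and
Wang~\cite{MSW}, it contains the limit interfaces of arbitrary solutions, with
bounded energy, of the fractional Allen--Cahn equation of order $s$. The boundary of
a stationary set is rectifiable~\cite{WWW}, and K.~Wang and Y.~Wang~\cite{WW} have
recently proved that it is smooth near any point with a tangent half-space. Hence
$\Sigma_E$ has dimension at most $n-2$. This bound is attained by the cylinders over
the cones
$$ S_k:=\{(r\cos\theta,r\sin\theta):\ r>0,\ \sin k\theta>0\}\subset\R^2,
\qquad k\ge2.$$
The boundary of $S_k$ consists of $k$ lines, and $S_1$ is a half-plane.

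The argument of~\cite{SV} compares $E$ with other sets, and so it gives no information
on stationary cones. To our knowledge these have not been classified, even in the
plane. In this paper we classify them in the plane and describe the singularities of
stationary sets in every dimension, up to a set of codimension~$3$. We do not address
the classification of minimizing cones in the remaining dimensions. Our first theorem
is the following.

\begin{theorem}\label{T1}
A cone in $\R^2$ is stationary if and only if it is a rotation of $S_k$ for some
$k\ge1$.
\end{theorem}

This rigidity is a nonlocal effect, since two lines crossing at any angle are
stationary for the length. The proof also shows that $S_k$ has the largest energy
among the cones with $2k$ rays, and this leads to our main result.

\begin{theorem}\label{T2}
Let $E$ be stationary in $\Omega\subset\R^n$. There is a set $N$ of Hausdorff
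dimension at most $n-3$, empty if $n=2$, with the following property. At every
$x\in(\partial E\cap\Omega)\setminus N$ the set $E$ has a unique tangent cone $C_x$,
which is a rotation of $S_k\times\R^{n-2}$ for some $k\ge1$. Moreover there is
$\alpha=\alpha(x)>0$ such that, for all small $r$,
\begin{equation}\label{rate}
\big|\big(E\,\triangle\,(x+C_x)\big)\cap B_r(x)\big|\le r^{n+\alpha}.
\end{equation}
\end{theorem}

The bound $n-3$ is optimal for every $s$, as one sees from the product of $\R^{n-3}$
with the axially symmetric cone in $\R^3$ constructed in~\cite{DDW}. In the plane we
obtain a complete local description, and also a description at infinity.

\begin{corollary}\label{C1}
If $E$ is stationary in $\Omega\subset\R^2$, then $\Sigma_E$ is locally finite in
$\Omega$. Near each $x\in\Sigma_E$, the boundary of $E$ consists of $2k\ge4$ arcs,
which are $C^{1,\alpha}$ up to $x$ and meet there at angles $\pi/k$.

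If $E$ is stationary in $\R^2$, $\partial E\neq\emptyset$ and
$\Per(E,B_R)\le CR^{2-s}$ for large $R$, then outside a ball $\partial E$ consists of
$2k$ unbounded arcs whose angular spacing tends to $\pi/k$. If $k=1$, then $E$ is a
half-plane.
\end{corollary}

In higher dimensions we obtain the regularity of the singular set.

\begin{corollary}\label{C2}
If $E$ is stationary in $\Omega\subset\R^n$, $n\ge 3$, then $\Sigma_E$ is covered by a
set of Hausdorff dimension at most $n-3$ and by countably many $(n-2)$-dimensional
submanifolds, each of class $C^{1,\alpha}$ for some $\alpha>0$.
\end{corollary}

Finally we determine when stability is enough for the conclusion of~\cite{SV}. A
stationary set is {\it stable on its regular part} if the second derivative of the
$s$-perimeter is nonnegative along the flow of any
$\xi\in C_c^\infty(\Omega\setminus\Sigma_E,\R^n)$. This is weaker than the stability
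under rearrangements used in~\cite{CSV}. Caselli~\cite{Ca} proved that planar cones
with this property are flat when $s$ is small, whereas the cross $S_2$ is stable when
$s$ is close to $1$ (see~\cite{Ca,Ts}).

\begin{theorem}\label{T3}
Let $\rm B$ be the Beta function. The function
\begin{equation}\label{q}
q(s):=\Big(\frac1{\cos(\pi s/2)}-1\Big){\rm B}\Big(\frac{2+s}2,\frac{2+s}2\Big)
-{\rm B}\Big(\frac{2+s}4,\frac{2+s}4\Big)-\frac2{1+s}
\end{equation}
has a unique zero $s_*$ in $(0,1)$.

If $s<s_*$ and $E$ is stationary in $\Omega\subset\R^n$ and stable on its regular
part, then $\Sigma_E$ has Hausdorff dimension at most $n-3$, and is empty if $n=2$.

If $s\ge s_*$, then $S_2\times\R^{n-2}$ is stable on its regular part.
\end{theorem}

Numerically $s_*\approx0.917$.

Let us describe the proofs. The interaction between two rays is a superposition of
exponentials of their angle. For each exponential, an inequality for the binary
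entropy shows that the energy increases when every ray moves towards the bisector of
its two neighbors. This gives Theorem~\ref{T1} and the maximality of $S_k$.
Superpositions of exponentials are familiar from the study of one-dimensional ground
states by reflection positivity~\cite{GLL}, and the maximality is similar to the
chessboard estimate used there. Here we need to treat all critical points.

Near $S_k\times\R^{n-2}$ we apply the maximality on each circle around the axis. This
bounds the excess of density by the failure of $E$ to be a cylindrical cone. The
passage from the circles to the whole ball is modeled on an estimate of
Simon~\cite{Si}. At the scales where the singular set spreads in $n-2$ directions, the
failure is in turn controlled by the monotonicity formula, as in Naber and
Valtorta~\cite{NV}, and the excess drops by a fixed factor. A counting argument, in the
spirit of~\cite{HS}, shows that on a set of dimension greater than $n-3$ this happens
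at a positive fraction of the scales.

Section~\ref{S2} contains the notation and the estimates on the circle, and
Theorem~\ref{T1} is proved in Section~\ref{S3}. The bound on the density is obtained in
Section~\ref{S4}. Theorem~\ref{T2} and its corollaries are proved in Section~\ref{S5},
and Theorem~\ref{T3} in Section~\ref{S6}.

\section{Preliminary estimates}\label{S2}

{\bf Notation.}

We set $a:=1-s$ and $\beta:=1+s/2$. Points of $\R^{n+1}_+$ are written $X=(x,z)$ with
$x\in\R^n$ and $z>0$, and $\R^n$ is identified with $\{z=0\}$. Balls in $\R^n$ are
denoted by $B_r(x)$, upper half-balls by $B_r^+(x)$, and $E_{x,r}:=(E-x)/r$.

The {\it extension} $u$ of $E$ is the bounded solution of $\dv(z^a\nabla u)=0$ in
$\R^{n+1}_+$ with trace $\chi_E-\chi_{E^c}$, see~\cite{CS}. It is continuous up to
$\R^n\setminus\partial E$. We define
$$\Theta_E(x,r):=r^{s-n}\int_{B_r^+(x)}|\nabla u|^2z^a\,dX,\qquad
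\Theta_E(x):=\lim_{r\to0}\Theta_E(x,r),$$
and we let $\Theta_k$ be the density of $S_k\times\R^{n-2}$ at the origin.

\

We use the following known facts about a set $E$ which is stationary in $\Omega$. The
first three are in Sections~2 and~6 of~\cite{MSW} (see also Section~2 of~\cite{WW}).

(A) For every $C^1$ vector field $\Xi$ with compact support in
$\R^{n+1}_+\cup\Omega$ and with $\Xi_{n+1}=0$ on $\R^n$,
\begin{equation}\label{first}
\int\Big[|\nabla u|^2\Big(\dv\Xi+a\,\frac{\Xi_{n+1}}z\Big)
-2\,\nabla u\cdot D\Xi\,\nabla u\Big]z^a\,dX=0 .
\end{equation}
For any set of locally finite $s$-perimeter the left hand side is a multiple of the
first variation. If $B_R(x)\Subset\Omega$ and $r<R$, then
\begin{equation}\label{mono}
\Theta_E(x,R)-\Theta_E(x,r)=2\int_{B_R^+(x)\setminus B_r^+(x)}
\frac{|(X-x)\cdot\nabla u|^2}{|X-x|^{n+2-s}}\,z^a\,dX.
\end{equation}

(B) Let $E_j$ be stationary in $B_{R_j}$, with $R_j\to\infty$ and
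$\limsup_j\Theta_{E_j}(0,R)<\infty$ for each $R$. Then a subsequence converges to a
stationary set in $\R^n$: the sets converge in $L^1_{\rm loc}$, the extensions strongly
in $H^1(B_R^+,z^a dX)$, and the boundaries locally in the Hausdorff distance. The limits
of $E_{x,r}$ as $r\to0$, for $x\in\partial E\cap\Omega$, are stationary cones of density
$\Theta_E(x)$, called tangent cones.

(C) Outside a set of Hausdorff dimension at most $n-3$, empty if $n=2$, each point of
$\partial E\cap\Omega$ has a tangent cone which is invariant under the translations of
an $(n-2)$-dimensional subspace.

(D) (Theorems~1.3 and~7.4 of~\cite{WW}.) There is $\delta_0=\delta_0(n,s)>0$ such that
$\partial E$ is smooth near any $x\in\partial E\cap\Omega$ with
$\Theta_E(x)<\Theta_1+\delta_0$. At such points the first variation gives
\begin{equation}\label{EL}
{\rm p.v.}\int_{\R^n}\frac{\chi_E(x')-\chi_{E^c}(x')}{|x-x'|^{n+s}}\,dx'=0 .
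\end{equation}

(E) (Section~6 of~\cite{CRS}; see~\cite{Mo} for the statement without minimality.)
There are $\eps_0,\gamma>0$ such that, if $E$ solves~\eqref{EL} in $B_1$ in the viscosity
sense and
$$\{x_n<-\eps_0\}\cap B_1\subset E\cap B_1\subset\{x_n<\eps_0\},$$
then $\partial E\cap B_{1/2}$ is a graph in the $x_n$ direction, with $C^{1,\gamma}$ norm
bounded in terms of $n$ and $s$.

\begin{lemma}\label{graph}
Suppose that $E_j$ converges to $F=S_k\times\R^{n-2}$ as in {\rm(B)}. On compact sets
disjoint from $\{0\}\times\R^{n-2}$, and for large $j$, the boundary of $E_j$ is a smooth
graph over $\partial F$. These graphs are bounded in $C^{1,\gamma}$ and tend to zero in
$C^1$.
\end{lemma}

\begin{proof}
Let $x\in\partial F$ lie off the axis, and fix $r$ with
$\Theta_F(x,r)<\Theta_1+\delta_0$. By the convergence of the extensions
and~\eqref{mono}, we have $\Theta_{E_j}<\Theta_1+\delta_0$ in a fixed neighborhood of $x$
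for large $j$. By (D), $\partial E_j$ is smooth and solves~\eqref{EL} there. Since the sets
and their boundaries converge, (E) applies in a small ball around $x$. A covering argument
and the Arzel\`a--Ascoli theorem complete the proof.
\end{proof}

We now turn to planar cones. The interaction between two rays is described by the even and
$2\pi$-periodic kernel
$$K(\theta):=\int_0^\infty\frac{r\,dr}{(1+r^2-2r\cos\theta)^{\beta}} .$$
It is decreasing on $(0,\pi]$ and of order $|\theta|^{-1-s}$ near $0$.

\begin{lemma}\label{ker}
There is a nonzero positive measure $\sigma$ on $(0,\infty)$ such that
$$K(\theta)=\int_0^\infty\sum_{l\in\Z}e^{-t|\theta+2\pi l|}\,d\sigma(t),
\qquad 0<\theta<2\pi.$$
\end{lemma}

\begin{proof}
The function $\psi(w):=e^w(1+e^w)^{-\beta}$ is holomorphic for $|{\rm Im}\,w|<\pi$, real
on $\R$, and decays exponentially in every smaller strip. Hence, for $|\omega|<\pi$, the
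Fourier transform of $\psi(\cdot+i\omega)$ is $e^{-\lambda\omega}\hat\psi(\lambda)$, and
$|\hat\psi|$ is even. We take $\omega=\pi-\theta$ and $r=e^\tau$. Plancherel's theorem
gives
$$K(\theta)=\int_\R|\psi(\tau+i\omega)|^2\,d\tau
=\frac1{2\pi}\int_0^\infty|\hat\psi(t/2)|^2\cosh\big(t(\pi-\theta)\big)\,dt .$$
It remains to note that
$\cosh(t(\pi-\theta))=\sinh(\pi t)\sum_l e^{-t|\theta+2\pi l|}$.
\end{proof}

A cone with $2k$ rays is given by an increasing sequence $(\theta_i)_{i\in\Z}$ with
$\theta_{i+2k}=\theta_i+2\pi$. We let $g:=(-1)^i$ on $(\theta_i,\theta_{i+1})$ and, for
$t>0$,
$$\ell_i:=\theta_{i+1}-\theta_i,\qquad
A_i^\pm=A_i^\pm(t):=\sum_{j\ge1}(-1)^{j-1}e^{-t|\theta_{i\pm j}-\theta_i|}\in(0,1).$$
Integration by parts gives
$t\int_0^\infty g(\theta_i\pm\theta)e^{-t\theta}d\theta=\pm(-1)^i(1-2A_i^\pm)$, and so
\begin{equation}\label{force}
\int_\R g(\theta_i+\theta)\,e^{-t|\theta|}\,d\theta
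=\frac{2(-1)^i}{t}\,(A_i^--A_i^+).
\end{equation}
The next inequality is the main step in the proof of Theorem~\ref{T1}.

\begin{lemma}\label{ent}
For every $t>0$,
\begin{equation}\label{key}
\sum_{i=1}^{2k}(\ell_i-\ell_{i-1})(A_i^--A_i^+)\ge0,
\end{equation}
and the inequality is strict unless all the $\ell_i$ are equal.
\end{lemma}

\begin{proof}
Let $H(A):=-A\log A-(1-A)\log(1-A)$. We claim that, if $A,A'>0$ and $A+A'<1$, then
\begin{equation}\label{H}
H(A)-H(A')\le(A-A')\log\frac{1-A}{A'},
\end{equation}
with equality only if $A=A'$. Indeed, let $d:=A-A'$. Replacing $\tau$ by $d-\tau$ in the
first logarithm below, we find
\begin{align*}
H(A)-H(A')&=\int_0^d\big[\log(1-A'-\tau)-\log(A'+\tau)\big]\,d\tau\\
&=\int_0^d\log\frac{1-A+\tau}{A'+\tau}\,d\tau .
\end{align*}
The last integrand is strictly decreasing in $\tau$, because $1-A>A'$. This
proves~\eqref{H}, for either sign of $d$.

By periodicity, the sum in~\eqref{key} is equal to
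$$\sum_{i=1}^{2k}\ell_i(A_i^--A_{i+1}^-)+\sum_{i=1}^{2k}\ell_i(A_{i+1}^+-A_i^+).$$
Both pairs $(A,A')=(A_i^-,A_{i+1}^-)$ and $(A,A')=(A_{i+1}^+,A_i^+)$ satisfy
$A'=e^{-t\ell_i}(1-A)$. For them~\eqref{H} reads
$$t\,\ell_i\,(A-A')\ge H(A)-H(A').$$
The right hand sides add up to zero over a period, and~\eqref{key} follows. If equality
holds, then $A_i^-$ is independent of $i$, and so is
$e^{-t\ell_i}=A_{i+1}^-/(1-A_i^-)$.
\end{proof}

The extension of a planar cone is homogeneous of degree zero. We denote by $h_g$ its
restriction to the half-sphere $S^2_+=\{\vartheta\in S^2:\vartheta_3>0\}$. It satisfies
$Lh_g=0$, where $L:=\vartheta_3^{-a}\,{\rm div}_S(\vartheta_3^a\nabla_S)$ and the subscript
indicates derivatives on the sphere. We set
$$\F(h):=\int_{S^2_+}|\nabla_Sh|^2\,\vartheta_3^a\,d\vartheta,$$
and we let $\F_k$ be the value of $\F(h_g)$ for the cone $S_k$.

\begin{corollary}\label{max}
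For every cone with $2k$ rays we have $\F(h_g)\le\F_k<\infty$. Moreover $\F_k$ and
$\Theta_k$ are strictly increasing in $k$.
\end{corollary}

\begin{proof}
We first check that, for a constant $c_s>0$,
\begin{equation}\label{FK}
\F(h_g)=c_s\int_0^{2\pi}\!\!\int_0^{2\pi}
(g(\theta)-g(\theta'))^2K(\theta-\theta')\,d\theta\,d\theta' .
\end{equation}
Suppose for a moment that $g$ is a smooth function on the circle, extended by homogeneity.
By~\cite{CS} the weighted normal derivative of $h_g$ is a multiple of
$(-\Delta)^{s/2}g$, that is, of
${\rm p.v.}\int(g(\theta)-g(\theta'))K(\theta-\theta')d\theta'$. Then~\eqref{FK} follows by
integrating by parts. Both sides are diagonal in the Fourier basis, so~\eqref{FK} extends to
all bounded $g$. The right hand side is finite when $g$ is piecewise constant, as $s<1$.

By Lemma~\ref{ker} we have $\F(h_g)=c_s\int P_t\,d\sigma(t)$, where
\begin{align*}
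P_t&:=\int_0^{2\pi}\!\!\int_\R(g(\theta)-g(\theta'))^2e^{-t|\theta-\theta'|}\,d\theta'd\theta\\
&\phantom{:}=\frac{8\pi}t-2\int_0^{2\pi}\!\!\int_\R g(\theta)g(\theta')e^{-t|\theta-\theta'|}\,d\theta'd\theta .
\end{align*}
By~\eqref{force}, $\partial P_t/\partial\theta_i=16\,(A_i^--A_i^+)/t$. We move the rays with
velocities $\dot\theta_i=\ell_i-\ell_{i-1}$. The $\ell_i$ then solve the discrete heat
equation, so they remain positive and converge to $\pi/k$. By Lemma~\ref{ent}, $P_t$ does not
decrease along this motion. Hence $\F(h_g)\le\F_k$.

For $S_k$ one computes $P_t=16k\,t^{-2}\tanh(\pi t/(2k))$, which is strictly increasing in
$k$. Finally, the extension of $S_k\times\R^{n-2}$ is that of $S_k$, so
$\Theta_k=c(n,s)\F_k$ by Fubini's theorem.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S3}

We prove the statement for cylinders: if $E\subset\R^2$ is a cone, then
$F=E\times\R^{n-2}$ is stationary if and only if $E$ is a rotation of some $S_k$.

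Let $F$ be stationary, and let $x\in\partial F$ lie off the axis. A tangent cone at $x$ is
invariant along the axis and along $x$, and hence it is a half-space. By (D), $\partial F$ is
smooth near $x$ and solves~\eqref{EL} there. Thus the rays of $\partial E$ are isolated, and
$E$ is a cone with $2k$ rays for some $k\ge1$.

We write~\eqref{EL} at a point of the ray $\theta_i$. Integrating out the last $n-2$ variables
and symmetrizing with respect to the ray, we obtain
$$\int_0^{2\pi}\big(g(\theta_i+\theta)+g(\theta_i-\theta)\big)K(\theta)\,d\theta=0 .$$
This integral converges absolutely, since the first factor vanishes near $0$ and $2\pi$. By
Lemma~\ref{ker}, Fubini's theorem and~\eqref{force},
$$\int_0^\infty\big(A_i^-(t)-A_i^+(t)\big)\,\frac{d\sigma(t)}t=0
\qquad\mbox{for all }i.$$
We multiply by $\ell_i-\ell_{i-1}$ and sum over a period. Lemma~\ref{ent} shows that all the
$\ell_i$ are equal, as desired.

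Conversely, $S_k\times\R^{n-2}$ is mapped to its complement by the reflection in any of its
hyperplanes, so~\eqref{EL} holds off the axis. Hence~\eqref{first} holds for fields vanishing
near the axis. The energy of the extension within distance $\eps$ of the axis is locally
$O(\eps^{2-s})$. Therefore cutting off a general field at this distance produces an error
$O(\eps^{1-s})$ in~\eqref{first}, and we let $\eps\to0$. This completes the proof of
Theorem~\ref{T1}.

\section{An upper bound for the density}\label{S4}

In this section we group the coordinates of $X$ as $Y=(x_1,x_2,z)\in\R^3_+$ and
$y=(x_3,\dots,x_n)$, and we write $Y=\rho\vartheta$ with $\vartheta\in S^2_+$. When $n=2$ the
variable $y$ is absent.

\begin{lemma}\label{dens}
For every $k\ge1$ there are $\delta\in(0,1/4)$ and $C$, depending only on $n$, $s$ and $k$,
such that the following holds. If $E$ is stationary in $B_{2/\delta}$ and
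$$\Theta_k\le\Theta_E(0)\le\Theta_E(0,1/\delta)\le\Theta_k+\delta,$$
then
$$\Theta_E(0,1/2)\le\Theta_k+CD,\qquad
D:=\int_{B_4^+}\big(|X\cdot\nabla u|^2+|\nabla_yu|^2\big)z^a\,dX .$$
\end{lemma}

\begin{proof}
We may assume that $D\le\delta$, since otherwise the claim is trivial. Note that
$Y\cdot\nabla_Yu=X\cdot\nabla u-y\cdot\nabla_yu$, so $D$ also controls this derivative.

{\it Step 1.} If $\delta$ is small, then each circle
$\{x_1^2+x_2^2=\rho^2\}\times\{y\}$, with $1\le\rho\le2$ and $|y|\le1$, meets $\partial E$
transversally at exactly $2k$ points.

Otherwise we take counterexamples with $\delta\to0$ and pass to the limit by (B). The limit has
density $\Theta_k$ at the origin. Its extension satisfies $X\cdot\nabla u=0$ and $\nabla_yu=0$
in $B_4^+$, and hence everywhere by analyticity. By Section~\ref{S3} and Corollary~\ref{max},
the limit is $S_k\times\R^{n-2}$ up to a rotation of $\R^2$. This contradicts
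Lemma~\ref{graph}.

{\it Step 2.} Let $u_{\rho,y}(\vartheta):=u(\rho\vartheta,y)$. We claim that
\begin{equation}\label{slice}
\int_{|y|\le1}\int_1^2\big(\F(u_{\rho,y})-\F_k\big)_+\,d\rho\,dy\le CD .
\end{equation}
In polar coordinates the equation for $u$ reads
$$-Lu_{\rho,y}=G:=(\rho\partial_\rho)^2u+(2-s)\rho\partial_\rho u+\rho^2\Delta_yu .$$
For almost every $(\rho,y)$ we have $\F(u_{\rho,y})<\infty$. Fix such a pair, let $g$ be the
boundary value of $u_{\rho,y}$, and set $W:=u_{\rho,y}-h_g$. By Step~1 and
Corollary~\ref{max}, $\F(h_g)\le\F_k$. The function $W$ has finite energy and tends to zero
along all but finitely many meridians. Since $a<1$, Hardy's inequality gives
$$\int_{S^2_+}W^2\vartheta_3^{a-2}\,d\vartheta\le C\F(W).$$
In particular, cutting off near the equator, we can approximate $W$ in energy by compactly
supported functions. Testing the equations of $h_g$ and $u_{\rho,y}$ with $W$, we obtain
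$$\F(u_{\rho,y})=\F(h_g)+\F(W),\qquad
\F(W)\le\int_{S^2_+}|WG|\,\vartheta_3^a\,d\vartheta .$$
By the Cauchy--Schwarz and Hardy inequalities,
\begin{equation}\label{G}
\F(u_{\rho,y})\le\F_k+C\int_{S^2_+}G^2\vartheta_3^{a+2}\,d\vartheta .
\end{equation}

Let $v$ run over the functions $X\cdot\nabla u$ and $\partial_{y_j}u$. Each of them solves
$\dv(z^a\nabla v)=0$ in $\R^{n+1}_+$. The interior Caccioppoli inequality, applied on balls of
radius comparable to their height, gives
$$\int_{B_3^+}|\nabla v|^2z^{a+2}\,dX\le C\int_{B_4^+}v^2z^a\,dX\le CD .$$
Since $|G|\le C\sum_v(|v|+|\nabla v|)$ in $B_3^+$, the claim follows by integrating~\eqref{G}.

{\it Step 3.} Let $\zeta=\zeta(\rho,y)$ be a smooth function of $X$, supported in $B_3$. We
use~\eqref{first} with the field $\Xi=\zeta Y$, which has no component in the $y$ directions.
This gives
\begin{equation}\label{poh}
\begin{split}
&\int|\nabla u|^2\big((2-s)\zeta+\rho\,\partial_\rho\zeta\big)z^a\,dX\\
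&\quad=2\int\Big[\frac{\partial_\rho\zeta}\rho\,(Y\cdot\nabla_Yu)^2
+(Y\cdot\nabla_Yu)\,\nabla_y\zeta\cdot\nabla_yu-\zeta|\nabla_yu|^2\Big]z^a\,dX ,
\end{split}
\end{equation}
and the right hand side is at most $C(\zeta)D$.

We fix a smooth nonincreasing function $\phi$, with $\phi=1$ on $[0,1/2]$ and $\phi=0$ on
$[1,\infty)$, and a nonnegative $\eta\in C_c^\infty(1,2)$ with
$\int\eta(\rho)\rho^{1-s}d\rho=1$. We define
$$w_1:=\phi(|X|),\qquad m(y):=\int_0^\infty w_1(\rho,y)\,\rho^{1-s}\,d\rho,\qquad
w_2:=\eta(\rho)\,m(y).$$
Then
$$\zeta(\rho,y):=\int_0^1(w_1-w_2)(t\rho,y)\,t^{1-s}\,dt$$
is smooth, vanishes if $\rho\ge2$ or $|y|\ge1$, and solves
$(2-s)\zeta+\rho\,\partial_\rho\zeta=w_1-w_2$. From~\eqref{poh} and~\eqref{slice} we get
\begin{align*}
\int|\nabla u|^2w_1z^a\,dX&\le\int|\nabla u|^2w_2z^a\,dX+CD\\
&\le\iint\F(u_{\rho,y})\,\eta(\rho)\rho^{1-s}m(y)\,d\rho\,dy+CD\\
&\le\F_k\int m\,dy+CD .
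\end{align*}
On the other hand, by monotonicity,
$$\int|\nabla u|^2w_1z^a\,dX=\int_{1/2}^1|\phi'(r)|\,r^{n-s}\,\Theta_E(0,r)\,dr
\ge c_\phi\,\Theta_E(0,1/2),$$
where $c_\phi:=\int|\phi'|r^{n-s}dr$. For the extension of $S_k\times\R^{n-2}$ the same integral
is equal both to $c_\phi\Theta_k$ and to $\F_k\int m\,dy$. Hence
$c_\phi\Theta_E(0,1/2)\le c_\phi\Theta_k+CD$.
\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{S5}

For $x\in\partial E\cap\Omega$ we set
$$e(x,r):=\Theta_E(x,r)-\Theta_E(x),$$
and we call $x$ {\it good} if, for some $\alpha>0$, we have $e(x,r)\le r^{2\alpha}$ for all small
$r$. The good points form a Borel set. From~\eqref{mono} we obtain, for $0<t\le1/2$ and
$B_5(x)\Subset\Omega$,
\begin{equation}\label{drop}
\int_{B_5^+(x)}|(X-x)\cdot\nabla u|^2z^a\,dX
\le5^{n+2}\big(e(x,5)-e(x,t)\big)+t^{n+1}e(x,t).
\end{equation}

{\it Step 1. At a good point the tangent cone is unique and~\eqref{rate} holds.}

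Let $u_r(X):=u(x+rX)$, and let $\|\cdot\|$ be the norm of $L^2(B_1^+,z^adX)$. By~\eqref{mono},
$$\|r\partial_ru_r\|^2=\|X\cdot\nabla u_r\|^2\le e(x,r)\le r^{2\alpha}.$$
Hence $u_r$ has a limit $u_0$ as $r\to0$, and $\|u_r-u_0\|\le Cr^\alpha$. All the tangent cones
at $x$ have extension $u_0$, so they coincide. The function $w:=u_r-u_0$ has bounded energy, and
on each vertical segment
$$|w(\cdot,0)|^2\le Ct^{s-2}\int_0^tw^2z^a\,dz+Ct^s\int_0^t|\partial_zw|^2z^a\,dz .$$
We choose $t=r^\alpha$ and integrate. This gives
$|(E_{x,r}\triangle C_x)\cap B_{1/2}|\le Cr^{\alpha s}$, which is~\eqref{rate} with a smaller
exponent.

By (C) and Section~\ref{S3}, outside a set of dimension at most $n-3$ (empty if $n=2$) every point
has a rotation of some $S_k\times\R^{n-2}$ as a tangent cone. So it is enough to show that, for
each $k$, the set
$$N_k:=\{x\in\partial E\cap\Omega:\ \Theta_E(x)=\Theta_k\mbox{ and $x$ is not good}\}$$
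is empty if $n=2$, and has dimension at most $n-3$ if $n\ge3$.

{\it Step 2. The case $n=2$.}

Let $\Theta_E(x)=\Theta_k$. For small $r$, Lemma~\ref{dens} and~\eqref{drop} apply to $E_{x,r}$
and give
$$e(x,tr)\le e(x,r/2)\le C\big(e(x,5r)-e(x,tr)\big)+Ct^3e(x,tr).$$
We fix $t\le 1/2$ with $Ct^3\le1/2$. Then $e(x,tr)\le\kappa\,e(x,5r)$ for some $\kappa<1$, and by
iteration $x$ is good.

{\it Step 3. Decay on wide cubes.}

From now on $n\ge3$, and we suppose by contradiction that $N_k$ has dimension greater than $n-3$.
By Frostman's lemma for Borel sets (Theorem~8.8 of~\cite{Ma}), there are $d>n-3$ and a probability
measure $\mu$, with compact support contained in $N_k$, such that
\begin{equation}\label{fro}
\mu(B_r(x))\le C_\mu r^d\qquad\mbox{for all $x$ and $r$.}
\end{equation}
By Dini's theorem, $e(\cdot,r)\to0$ uniformly on ${\rm spt}\,\mu$. So for small $r$, and all
$x\in{\rm spt}\,\mu$, Lemma~\ref{dens} applies to every rotation of $E_{x,r}$.

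Let $M\ge10$ be a large integer. We consider the grid of half-open cubes of side $M^{-j}$ and
diameter $r_j:=\sqrt n\,M^{-j}$, and we discard those of zero measure. We only use generations
$j\ge j_0$, with $j_0$ so large that the previous remark applies to $r=r_j$. For such a cube $Q$,
let $\mu_Q$ be the restriction of $\mu$ to $Q$, normalized to have mass one. Let
$\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of its covariance matrix, and let
$v_1,\dots,v_n$ be corresponding orthonormal eigenvectors. We call $Q$ {\it wide} if
$$\lambda_{n-2}\ge M^{-3}r_j^2 .$$

We claim that, if $M$ is large, there is $\kappa\in(0,1)$ such that for every wide cube
\begin{equation}\label{wide}
\int_Qe(x,5r_{j+1})\,d\mu(x)\le\kappa\int_Qe(x,5r_j)\,d\mu(x).
\end{equation}
To see this we rescale so that $r_j=1$. We set $t:=5/M$ and
$\bar e(r):=\int e(x,r)\,d\mu_Q(x)$. A variance is at most the corresponding second moment, so at
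each point $X$ we have
$$M^{-3}\sum_{i=1}^{n-2}|v_i\cdot\nabla u|^2\le\sum_{i=1}^n\lambda_i|v_i\cdot\nabla u|^2
\le\int|(X-x')\cdot\nabla u|^2\,d\mu_Q(x').$$
We apply Lemma~\ref{dens} with center $x\in Q\cap{\rm spt}\,\mu$ and with the $y$ directions given by
$v_1,\dots,v_{n-2}$. Since $B_4^+(x)\subset B_5^+(x')$ for $x'\in Q$, we can
use~\eqref{drop} at $x$ and at $x'$. After averaging in $x$ we obtain
$$\bar e(t)\le\bar e(1/2)\le CM^3\big(\bar e(5)-\bar e(t)\big)+CM^{2-n}\,\bar e(t),$$
with $C$ independent of $M$. Since $n\ge3$, the last term can be absorbed when $M$ is large. This
proves~\eqref{wide}.

Let $Q_j(x)$ be the cube of generation $j$ containing $x$, and let $\omega_j(x)$ be the number of
wide cubes among $Q_{j_0}(x),\dots,Q_{j-1}(x)$. Both $\omega_j$ and $\omega_{j+1}$ are constant on
each cube of generation $j$. By monotonicity, \eqref{wide} holds with $1$ in place of $\kappa$ on
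every cube. Hence
$$\int e(x,5r_j)\,\kappa^{-\omega_j(x)}\,d\mu(x)$$
is nonincreasing in $j$. We multiply by $j^{-2}$ and sum, and we find that for $\mu$-almost every $x$
\begin{equation}\label{dec}
e(x,5r_j)\le C(x)\,j^2\,\kappa^{\omega_j(x)}\qquad\mbox{for all }j\ge j_0 .
\end{equation}

{\it Step 4. A positive fraction of the cubes are wide.}

Let $p_i:=\mu_Q(Q^i)$, where $Q^i$ are the $M^n$ children of a cube $Q$ of generation $j$. By
H\"older's inequality,
\begin{equation}\label{all}
\sum_ip_i^{3/4}\le M^{n/4}=M^{3/4}M^{(n-3)/4}.
\end{equation}
Suppose that $Q$ is not wide. Let $\Pi$ be the affine space through the barycenter of $\mu_Q$ spanned
by $v_1,\dots,v_{n-3}$. Then
$$\int{\rm dist}(x,\Pi)^2\,d\mu_Q=\lambda_{n-2}+\lambda_{n-1}+\lambda_n\le3M^{-3}r_j^2 .$$
At most $C(n)M^{n-3}$ children come within distance $r_j/M$ of $\Pi$. By Chebyshev's inequality the
others have total mass at most $3/M$. We apply H\"older's inequality to the two groups separately, and
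we get
\begin{equation}\label{thin}
\sum_ip_i^{3/4}\le\big(C(n)M^{n-3}\big)^{1/4}+M^{n/4}(3/M)^{3/4}\le C_0M^{(n-3)/4},
\end{equation}
where $C_0\ge1$ depends only on $n$.

By~\eqref{all} and~\eqref{thin}, the quantities
$$I_j:=\int\mu(Q_j(x))^{-1/4}\,M^{-3\omega_j(x)/4}\,d\mu(x)$$
satisfy $I_{j+1}\le C_0M^{(n-3)/4}I_j$. We choose $M$ so large that also
$C_0M^{-(d-n+3)/4}\le1/4$. Then~\eqref{fro} gives
$$\int M^{-3\omega_j/4}\,d\mu\le CM^{-jd/4}I_j\le C\,4^{-j},$$
with $C$ independent of $j$. Thus $\sum_j2^jM^{-3\omega_j(x)/4}<\infty$ for $\mu$-almost every $x$. At
these points $\omega_j(x)\ge cj$ for large $j$, with $c=c(M)>0$.

By~\eqref{dec}, it follows that $\mu$-almost every point is good. This contradicts
${\rm spt}\,\mu\subset N_k$ and completes the proof of Theorem~\ref{T2}.

\begin{proof}[Proof of Corollary~\ref{C1}]
Let $x\in\Sigma_E$. By Theorem~\ref{T2} and (D) we may assume that $C_x=S_k$ with $k\ge2$. By
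Lemma~\ref{graph}, for all small $r$ the boundary of $E_{x,r}$ in $B_2\setminus B_{1/2}$ consists of $2k$
smooth graphs over the rays, bounded in $C^{1,\gamma}$. In particular $x$ is isolated in the relatively
closed set $\Sigma_E$. By~\eqref{rate} these graphs are $O(r^\alpha)$ in $L^1$. By interpolation they are
$O(r^{\alpha'})$ in $C^{1,\alpha'}$ for some $\alpha'>0$. Scaling back, we find that the $2k$ arcs are
$C^{1,\alpha'}$ up to $x$ and tangent to the rays.

For the second statement we take $0\in\partial E$. The growth assumption bounds $\Theta_E(0,R)$, by
Lemma~2.10 of~\cite{MSW}. By (B) and~\eqref{mono}, the limits of $E_{0,R}$ as $R\to\infty$ are stationary
cones with a common density. By Theorem~\ref{T1} and Corollary~\ref{max} they are rotations of the same
$S_k$, and Lemma~\ref{graph} gives the $2k$ arcs. If $k=1$, then
$\Theta_1\le\Theta_E(0)\le\Theta_E(0,R)\le\Theta_1$ for all $R$. Hence $E$ is a cone of density $\Theta_1$,
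that is, a half-plane.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C2}]
The set $\Sigma_E\setminus N$ is the union of the sets $G_m$, $m\ge2$, of those points where $2\le k\le m$
and~\eqref{rate} holds with $\alpha=1/m$ for all $r<1/m$. If $x,x'\in G_m$ and $r:=|x-x'|$ is small, then
$$\big|\big((x+C_x)\,\triangle\,(x'+C_{x'})\big)\cap B_{2r}(x)\big|\le Cr^{n+1/m}.$$
So, in $B_{2r}(x)$, each hyperplane bounding $x+C_x$ lies within distance $Cr^{1+1/m}$ of a hyperplane
bounding $x'+C_{x'}$. Distinct hyperplanes of one cone meet at an angle of at least $\pi/m$, and therefore
the same estimate holds for the two axes. By Whitney's extension theorem, near each of its points $G_m$ is
contained in a $C^{1,1/m}$ graph over the axis at that point.
\end{proof}

\section{Proof of Theorem~\ref{T3}}\label{S6}

Let $F=S_k\times\R^{n-2}$, with outer normal $\nu$. For a field $\xi$ supported away from the axis and
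$f:=\xi\cdot\nu$, the second variation is (see~\cite{DDW,FFMMM})
$$\mathcal Q_n(f):=\iint_{\partial F\times\partial F}
\frac{(f(x)-f(x'))^2-|\nu(x)-\nu(x')|^2f(x)^2}{|x-x'|^{n+s}} .$$

{\it Step 1. Reduction to the plane.}

We check that $\mathcal Q_n\ge0$ if and only if $\mathcal Q_2\ge0$. Here $x\in\partial S_k$ and
$y\in\R^{n-2}$. The integral in $y$ of the kernel is a multiple $c$ of the planar kernel. If
$\bar f(x):=\|f(x,\cdot)\|_{L^2}$, then the triangle inequality in $L^2(\R^{n-2})$ gives
$\mathcal Q_n(f)\ge c\,\mathcal Q_2(\bar f)$. Conversely, if $\eta\in C_c^\infty(\R^{n-2})$ and
$\|\eta\|_{L^2}=1$, then
$$R^{2-n}\mathcal Q_n\big(f(x)\eta(y/R)\big)\to c\,\mathcal Q_2(f)\qquad\mbox{as }R\to\infty,$$
because the squared increments of the cutoff contribute only $O(R^{-1-s})$.

{\it Step 2. The stability of $S_k$.}

We use the substitution behind Hardy's inequality, as in~\cite{DDW,Ca,Ts}. Let $\theta_j:=j\pi/k$, and write
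$f=r^{s/2}f_j(\log r)$ on the ray $\theta_j$. We set
$$P(\tau,\theta):=(2\cosh\tau-2\cos\theta)^{-\beta}.$$
The normals on the rays $\theta_i$ and $\theta_j$ have scalar product $(-1)^{i-j}\cos\theta_{i-j}$. With
$r=e^\tau$ and $r'=e^{\tau'}$ we obtain
$$\mathcal Q_2(f)=\sum_{i,j}\iint(f_i(\tau)-f_j(\tau'))^2P(\tau-\tau',\theta_{i-j})\,d\tau\,d\tau'
+2q_k\sum_i\int f_i^2\,d\tau,$$
where
$$q_k:=\sum_{j=0}^{2k-1}\int_\R\Big((-1)^j\cos\theta_j\,\cosh\frac{s\tau}2-1\Big)P(\tau,\theta_j)\,d\tau .$$
If we take $f_j(\tau)=\eta(\tau/R)$ for all $j$, with $\eta\in C_c^\infty(\R)$, then the first term of
$\mathcal Q_2$ tends to zero as $R\to\infty$. Hence $S_k$ is stable on its regular part if and only if
$q_k\ge0$.

We introduce
\begin{align*}
I&:=\int_\R\Big(\cosh\frac{s\tau}2-1\Big)P(\tau,0)\,d\tau
=\int_0^1\frac{(1-r^{s/2})^2}{(1-r)^{2+s}}\,dr,\\
p(\theta)&:=\int_\R P(\tau,\theta)\,d\tau,\\
b(\theta)&:=\cos\theta\int_\R\cosh\frac{s\tau}2\,P(\tau,\theta)\,d\tau
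=\int_0^\infty\frac{\cos\theta\,dr}{(1+r^2-2r\cos\theta)^\beta}=K(\theta)-\frac1s .
\end{align*}
The functions $p$ and $b$ are decreasing on $(0,\pi]$, and
$$p(\pi)={\rm B}(\beta,\beta),\qquad 2p(\pi/2)={\rm B}(\beta/2,\beta/2),\qquad
b(\pi)=-\frac1{1+s}.$$
In this notation,
\begin{equation}\label{qk}
q_k=I-\sum_{j=1}^{2k-1}p(\theta_j)-\sum_{j=1}^{2k-1}(-1)^{j-1}b(\theta_j).
\end{equation}
In particular
$$q_2=I-2p(\pi/2)-p(\pi)-\frac1{1+s}.$$
As $s$ goes from $0$ to $1$, the integral $I$ increases from $0$ to $\infty$, while the three subtracted terms
are positive and decreasing. So $q_2$ is strictly increasing and has a unique zero $s_*$. Expanding the square
and using the analytic continuation of the Beta function, we find
$$I=-\frac1{1+s}-\frac{2\,\Gamma(\beta)\,\Gamma(-1-s)}{\Gamma(-s/2)}
=\frac{{\rm B}(\beta,\beta)}{\cos(\pi s/2)}-\frac1{1+s}.$$
Thus $q_2$ is the function $q$ in~\eqref{q}. This proves the statement for $s\ge s_*$.

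We now show that $q_k\le q_2$ for $k\ge3$. The numbers $b(\theta_j)-b(\pi)$ decrease to zero for
$1\le j\le k$, and they are unchanged when $j$ is replaced by $2k-j$. Hence the alternating sum in~\eqref{qk} is
at least $b(\pi)$. Since $P$ is a convex function of $\cos\theta$, we also have
$$\sum_{j=1}^{2k-1}p(\theta_j)\ge2p(\pi/3)+2p(2\pi/3)+p(\pi)\ge4p(\pi/2)+p(\pi).$$
Therefore, using $t(1-t)\le1/4$ in the Beta integral,
$$q_2-q_k\ge{\rm B}(\beta/2,\beta/2)-\frac2{1+s}\ge2^{1-s/2}-\frac2{1+s}\ge0 .$$
We conclude that, for $s<s_*$, no cone $S_k\times\R^{n-2}$ with $k\ge2$ is stable on its regular part.

{\it Step 3. Conclusion.}

Let $s<s_*$, let $E$ be stable on its regular part, and suppose that there is a point
$x_0\in\Sigma_E\setminus N$, with $N$ as in Theorem~\ref{T2}. After a rotation, $E_{x_0,r}$ converges to
$F=S_k\times\R^{n-2}$ with $k\ge2$.

Let $\xi$ be a smooth field with compact support disjoint from the axis. By Lemma~\ref{graph}, for small $r$ the
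set $E_{x_0,r}$ is smooth near ${\rm spt}\,\xi$, so its second variation along $\xi$ is nonnegative. By a change
of variables, this second variation is the integral over $E_{x_0,r}\times E_{x_0,r}^c$ of the kernel
$$\frac{d^2}{dt^2}\Big|_{t=0}\,
\frac{\det D\Phi_t(x)\,\det D\Phi_t(x')}{|\Phi_t(x)-\Phi_t(x')|^{n+s}} .$$
This kernel is bounded by $C|x-x'|^{-n-s}$, and it vanishes when both points lie outside ${\rm spt}\,\xi$. By
Lemma~\ref{graph} the region $|x-x'|<\eps$ contributes $O(\eps^{1-s})$, uniformly in $r$. On the remaining region
we use dominated convergence.

It follows that $F$ is stable on its regular part, which contradicts Step~2. Hence $\Sigma_E\subset N$, and the
proof of Theorem~\ref{T3} is complete.

\end{document}
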